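# Knot Concordance and Torsion: A Proof by Averaging

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The only torsion known in the classical knot concordance group $\mathcal C_1$ has order two. By contrast, Levine [L1, L2] mapped $\mathcal C_1$ onto an algebraic concordance group $\mathcal G$ that has infinitely many elements of order four. Livingston and Naik found that the homology of the 2-fold branched cover $M_K$ can by itself prevent a knot $K$ representing such an element from being torsion. They treated the case $n=1$ of the following theorem in [LN1]; the general case is the main result of [LN2].

**1.1 Theorem.** *Suppose that $p\equiv 3 \pmod 4$ is prime and that the $p$-primary summand of $H_1(M_K)$ is cyclic of order $p^n$, with $n$ odd. Then $K$ has infinite order in $\mathcal C_1$.*

If a sum of copies of $K$ is slice, each vector in a certain metabolizer gives a linear relation among the Casson-Gordon invariants of $K$. The difficulty lies in solving these relations when the metabolizer is unknown. The only earlier proof we know is that of [LN2]. It puts the metabolizer in echelon form, constructs a special vector at each power of $p$, and uses primitive roots to turn the resulting relations into elements of group rings. An estimate at roots of unity and a descending induction then finish the argument.

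Our purpose is to give a proof that needs none of these steps. Because $-1$ is not a square modulo $p$, any two coordinates vary independently over the relevant part of the metabolizer. We fix one coordinate and average the relations. This shows that the invariant does not depend on that coordinate, which is impossible.

The argument suggests that only vectors with at most two nonzero entries matter. With some more work, this observation removes the hypothesis that the group is cyclic.

**1.2 Theorem.** *If some prime $p\equiv 3\pmod 4$ has odd exponent in $|H_1(M_K)|=|\Delta_K(-1)|$, then $K$ has infinite order in $\mathcal C_1$.*

**1.3 Corollary.** *Some class of order four in $\mathcal G$ is represented only by knots of infinite order. Hence Levine's homomorphism $\mathcal C_1\to\mathcal G$ has no splitting.*

This confirms Conjecture 1.5 of [LN2]. The closest earlier result we know for noncyclic groups is in [LN3], which excludes order four when the 3-primary summand is $\mathbf Z_3\oplus \mathbf Z_{3^{2i}}$.

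The topological input here is the same as in [LN1, LN2], and so is the character that gives the contradiction in Theorem 1.1. Concordance invariants have been summed over cyclic subgroups in [GRS] and [I]. The restriction on isotropic vectors with two nonzero entries appears, for $p=3$, in the case analysis of [LN3]. Lemma 3.1 adapts a standard fact of coding theory: the coordinates of a linear code are pairwise independent and uniform when the dual code has no word of weight one or two (see [D]). Section 4 uses a Fourier transform, a tool that Miller Eismeier [ME] applied to $d$-invariants of connected sums.

Section 2 collects the topology, which holds in the smooth category and, by [FQ], in the locally flat category. Section 3 proves Theorem 1.1 and uses nothing from later sections. Section 4 proves Theorem 1.2, and Section 5 contains examples and the proof of the corollary.

## 2 Background and notation

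### 2.1 Knots and linking forms

We write $dK$ for the connected sum of $d$ copies of $K$, so $K$ has finite order exactly when $dK$ is slice for some $d\ge 2$. Fix an odd prime $p$, and let $H_p$ be the $p$-primary summand of $H_1(M_K)$. It carries a nonsingular symmetric linking form $\beta$ with values in $\mathbf Q/\mathbf Z$. The corresponding group for $dK$ is $H_p^d$, with the form $\beta(x,y)=\sum_i\beta(x_i,y_i)$.

For a nonsingular form on a finite abelian group $H$, let $A^\perp$ denote the annihilator of a subgroup $A$. Duality for finite abelian groups gives
$$|A|\,|A^\perp|=|H|,\qquad A^{\perp\perp}=A,\qquad (A\cap A')^\perp=A^\perp+A'^\perp .$$
A *metabolizer* is a subgroup $L$ with $L=L^\perp$.

### 2.2 Casson-Gordon invariants

An element $a\in H_p$ defines a character $\chi_a=\beta(a,\cdot)$ on $H_1(M_K)$. Let $\sigma(K,\chi_a)\in\mathbf Q$ be the invariant called $\sigma_1\tau(K,\chi_a)$ in [CG1]. We abbreviate it to $\sigma_a$. For the trivial character, $\sigma_0=0$ [Lt, Corollary B2]. We quote the slicing obstruction of Casson and Gordon [CG1] and the additivity theorem of Gilmer [Gi].

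**2.3 Theorem.** *For a slice knot $J$, the $p$-primary summand of $H_1(M_J)$ has a metabolizer $L$ such that $\sigma(J,\chi_x)=0$ for every $x\in L$.*

**2.4 Theorem.** *For characters $\chi_i$ of $p$-power order on $H_1(M_{K_i})$,*
$$\sigma(K_1\#K_2,\chi_1\oplus\chi_2)=\sigma(K_1,\chi_1)+\sigma(K_2,\chi_2).$$

Thus, if $dK$ is slice, there is a metabolizer $L\subset H_p^d$ with
$$\sigma_{x_1}+\cdots+\sigma_{x_d}=0\qquad\text{for all }x\in L. \tag{1}$$

We also need a way to see that an invariant is nonzero. For completeness we include the bordism argument of [LN1, Sections 3 and 4], which is written there for characters of prime order.

**2.5 Lemma.** *If $\sigma_a=0$, then $\beta(a,a)=0$.*

**Proof.** Let $a$ have order $q>1$, and regard $\chi=\chi_a$ as a map onto $\mathbf Z_q$. We recall the definition of $\sigma$. Oriented bordism agrees with homology in dimension three, so by the Künneth formula projection gives
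$$\Omega_3(\mathbf Z_q\oplus\mathbf Z)\cong\Omega_3(\mathbf Z_q)\cong\mathbf Z_q.$$
Hence, for a closed oriented 3-manifold $N$ with a map $\phi\colon H_1(N)\to\mathbf Z_q\oplus\mathbf Z$, the union of $q$ copies of $(N,\phi)$ bounds some $(W,\phi)$. One sets
$$\sigma(N,\phi)=(\operatorname{sign}_\phi W-\operatorname{sign}W)/q .$$
The integer $\operatorname{sign}_\phi W$ is the signature at $t=1$ (the mean of the two one-sided limits) of the intersection form with twisted coefficients in $\mathbf C(t)$. By definition $\sigma_a=\sigma(N_K,\chi\oplus \mathrm{id})$, where $N_K$ is 0-surgery on the lift of $K$ to $M_K$, so that $H_1(N_K)=H_1(M_K)\oplus\mathbf Z$.

By Novikov additivity, attaching $q$ copies of a bordism to $W$ changes $\sigma$ by an integer. So $\sigma$ induces a homomorphism $\Omega_3(\mathbf Z_q\oplus\mathbf Z)\to\mathbf Q/\mathbf Z$. For $q$-surgery on the unknot, with the meridian sent to $(1,0)$, one has $\sigma=\pm(q-2)/q$ [CG2, Lemma 3.1]. As $q$ is odd, this has order $q$ in $\mathbf Q/\mathbf Z$, and the homomorphism is injective.

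If $\sigma_a=0$, it follows that $N_K$ bounds over $\mathbf Z_q$. So does $(M_K,\chi)$, since the lift of $K$ is null-homologous and $\chi$ therefore extends over the trace of the surgery. Hence the characteristic number $\langle\chi\cup b\chi,[M_K]\rangle\in\mathbf Z_q$ vanishes, where $b$ is the Bockstein. By the cohomological description of the linking form, this number divided by $q$ is $\pm\beta(a,a)$. ∎

## 3 Proof of Theorem 1.1

Write $n=2m+1$ and identify $H_p$ with $\mathbf Z_{p^n}$, so that $\beta(a,b)=uab/p^n$ for some $u$ prime to $p$. Let $B=p^mH_p$. Its annihilator is $B^\perp=p^{m+1}H_p$.

Suppose that $dK$ is slice, with $d\ge2$. Take $L$ as in (1), and put $V=L\cap B^d$.

**3.1 Lemma.** *For $i\ne j$, the projection $V\to B\times B$, $x\mapsto(x_i,x_j)$, is onto.*

**Proof.** We may take $(i,j)=(1,2)$. Let $P\subset H_p^2$ be the image. By duality it suffices to show that $P^\perp\subset B^\perp\times B^\perp$.

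If $(y,z)\in P^\perp$, then
$$(y,z,0,\dots,0)\in V^\perp=L+(B^\perp)^d.$$
So some $v\in L$ is congruent to $(y,z,0,\dots,0)$ modulo $p^{m+1}$. The equation $\beta(v,v)=0$ then reads
$$v_1^2+v_2^2\equiv0\pmod{p^{2m+1}}.$$
Since $-1$ is not a square modulo $p$, the exponent of $p$ in a nonzero sum of squares $r^2+s^2$ is twice its exponent in $\gcd(r,s)$. Hence $p^{m+1}$ divides $v_1$ and $v_2$, and so it divides $y$ and $z$. ∎

Let $\mu$ be the mean of $\sigma_b$ over $b\in B$. Fix $a\in B$, and average (1) over the vectors $x\in V$ with $x_1=a$. The fibers of a surjective homomorphism have equal size, so by the lemma each of the other coordinates takes every value in $B$ equally often. Therefore
$$\sigma_a+(d-1)\mu=0 .$$
Thus $\sigma_a$ is the same for all $a\in B$, and in particular $\sigma_{p^m}=\sigma_0=0$. But $\beta(p^m,p^m)=u/p\neq0$, contrary to Lemma 2.5. This proves Theorem 1.1. ∎

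## 4 Proof of Theorem 1.2

Suppose that $dK$ is slice. By Section 2, there is a finite abelian $p$-group $H$ with a nonsingular symmetric form $\beta$, a function $f\colon H\to\mathbf Q$, and a metabolizer $L\subset H^d$ such that:

(a) $\sum_i f(x_i)=0$ for all $x\in L$, so in particular $f(0)=0$;

(b) $f(a)=0$ implies $\beta(a,a)=0$;

(c) $|H|$ is an odd power of $p$.

Among all such algebraic data, choose one with $|H|$ least. For $y\in H$, let $y^{(i)}\in H^d$ have $i$th entry $y$ and all other entries zero.

**4.1 Lemma.** *Let $I$ be a subgroup of $H$ with $I\subset I^\perp$. If $f(a+w)=f(a)$ for all $a\in I^\perp$ and $w\in I$, then $I=0$.*

**Proof.** Both $f$ and $\beta$ descend to $H'=I^\perp/I$. The induced form is nonsingular, and $|H|=|I|^2|H'|$. With $J=I^d$ we have
$$\big((L\cap J^\perp)+J\big)^\perp=(L+J)\cap J^\perp=(L\cap J^\perp)+J,$$
so the image of $L\cap J^\perp$ in $(H')^d$ is a metabolizer. Conditions (a), (b) and (c) are inherited, and minimality gives $I=0$. ∎

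Expand $f$ in characters,
$$f(a)=\sum_{y\in H}c(y)\exp\big(2\pi\sqrt{-1}\,\beta(y,a)\big),$$
and let $S=\{y\ne0 : c(y)\ne0\}$.

**4.2 Lemma.** *No vector of $L$ has exactly one nonzero entry, and $S$ generates $H$.*

**Proof.** Fix $i$ and let $I=\{w: w^{(i)}\in L\}$, so that $I\subset I^\perp$. Since $L=L^\perp$, the group $I$ is the annihilator of the $i$th projection of $L$. Hence every $a\in I^\perp$ is the $i$th entry of some $x\in L$. For $w\in I$, applying (a) to $x$ and to $x+w^{(i)}$ gives $f(a+w)=f(a)$. By Lemma 4.1, $I=0$.

Next let $I=\langle S\rangle^\perp$. The expansion shows that $f$ is invariant under translation by $I$, so $f$ vanishes on $I$. By (b), $\beta(w,w)=0$ for all $w\in I$. Since $p$ is odd, this implies $I\subset I^\perp$. Again $I=0$, so $\langle S\rangle=H$. ∎

Put $T=\{y^{(i)}: y\in S,\ 1\le i\le d\}$.

**4.3 Lemma.** *There is an involution $s\mapsto s^*$ of $T$ with $\beta(s^*,t^*)=-\beta(s,t)$ for all $s,t\in T$.*

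**Proof.** Call two distinct elements of $T$ *partners* if their difference lies in $L$. By Lemma 4.2, partners lie in different summands of $H^d$.

Condition (a) says that
$$d\,c(0)+\sum_{y^{(i)}\in T}c(y)\exp\big(2\pi\sqrt{-1}\,\beta(y^{(i)},x)\big)=0\qquad\text{for all }x\in L.$$
Two vectors define the same character of $L$ exactly when their difference lies in $L^\perp=L$. By Lemma 4.2, no element of $T$ defines the trivial character. Since distinct characters are linearly independent, every element of $T$ must have a partner.

Suppose that $s,t\in T$ satisfy $\beta(s,t)\neq0$, and let $s^*,t^*$ be any partners of them. Then $s$ and $t$ lie in one summand, and neither $s^*$ nor $t^*$ lies in it. So
$$0=\beta(s-s^*,t-t^*)=\beta(s,t)+\beta(s^*,t^*). \tag{2}$$
In particular $\beta(s^*,t^*)\ne0$, and $s^*$ lies in the same summand as $t^*$.

Every $s$ admits such a $t$, because $S$ generates $H$. Keeping $t$ and $t^*$ fixed, we see that all partners of $s$ lie in one summand, and so they coincide by Lemma 4.2. Thus $s\mapsto s^*$ is a well-defined involution. Applying (2) to $(s,t)$ or to $(s^*,t^*)$ gives the required identity whenever either side is nonzero. ∎

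Let $\Gamma$ be the graph with vertex set $S$ in which $y$ and $z$ are joined by an edge labeled $\beta(y,z)$ whenever this is nonzero; loops are allowed. Let $\overline\Gamma$ be the same graph with its labels negated. By Lemma 4.3, the disjoint union of $d$ copies of $\Gamma$ is isomorphic to that of $d$ copies of $\overline\Gamma$. Counting connected components of each labeled isomorphism type, and dividing by $d$, gives $\Gamma\cong\overline\Gamma$.

So there is a permutation $g$ of $S$ with $\beta(gy,gz)=-\beta(y,z)$. The pairs $(y,gy)$ generate a subgroup $D\subset H^2$ with $D\subset D^\perp$. It projects onto $H$, so $|D|\ge|H|$, and hence $D$ is a metabolizer of $H^2$.

However, for $p\equiv3\pmod4$ the Witt group of linking forms on $p$-groups is $W(\mathbf F_p)\cong\mathbf Z_4$, and any form on a group of nonsquare order represents a generator (see [MH, Chapter IV] and [Li, Section 5 and Appendix A]). By (c), $H^2$ therefore has no metabolizer. This contradiction proves Theorem 1.2. ∎

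## 5 Examples

The averaging of Section 3 is easy to see in a case considered in [LN1].

**5.1 Example.** Let $H_p=\mathbf Z_7$ and $d=4$, and let $L$ be spanned by $(1,0,2,3)$ and $(0,1,-3,2)$. The vectors of $L$ with first entry $a$ are
$$(a,\ b,\ 2a-3b,\ 3a+2b),\qquad b\in\mathbf Z_7.$$
Each of the last three entries runs once through $\mathbf Z_7$. Adding the seven relations gives $7\sigma_a+3\sum_b\sigma_b=0$, whatever the value of $a$.

For $p\equiv1\pmod4$ the independence fails. In the metabolizer of $\mathbf Z_5^2$ spanned by $(1,2)$, each coordinate determines the other. This is the situation of the figure eight knot, which has order two.

**5.2 Example.** The Seifert matrix
$$\begin{pmatrix}21&53\\52&21\end{pmatrix}$$
is given in [LN2] as a case beyond the reach of Theorem 1.1, since here $H_1(M_K)=\mathbf Z_3\oplus\mathbf Z_9\oplus\mathbf Z_7\oplus\mathbf Z_{49}$. Order four was excluded in [LN3]. By Theorem 1.2, every knot with this matrix has infinite order.

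**Proof of Corollary 1.3.** Let $K$ be a knot with Alexander polynomial $5t^2-11t+5$. It has order four in $\mathcal G$ [L2, Corollary 23], and $\Delta_K(-1)=21$. If $J$ represents the same class, then $J\#-K$ is algebraically slice, so $21\,|\Delta_J(-1)|$ is a square. Thus 3 has odd exponent in $\Delta_J(-1)$, and $J$ has infinite order by Theorem 1.2. A splitting would supply a representative of finite order. ∎

Conjecture 1.4 of [LN2], that every knot of algebraic order four has infinite order, is not settled here. A knot can have algebraic order four although every prime has even exponent in its determinant.
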